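\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}\newcommand{\hG}{\widehat\Gamma}\newcommand{\hX}{\widehat X}
\newcommand{\tM}{\widetilde M}\newcommand{\sM}{\mathsf M}
\newcommand{\bs}{\mathbf s}\newcommand{\bg}{\mathbf g}
\newcommand{\TA}{T_{\mathrm{A,con}}}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\ev}{ev}
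\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{The modified Gamma conjecture I for all Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of the modified Gamma conjecture I for every Fano manifold. It was formulated by Galkin, Hu, Iritani, Ke, Li and Su, who proved it in the toric case. It follows that the original Gamma conjecture I holds exactly when the simple rightmost eigenvalue is the A-model conifold value. The proof uses no mirror. It obtains the flat section of the Gamma class as a limit of equivariant multiplicities of jet schemes of the anticanonical cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gamma conjecture I and its modification}
Let $X$ be a Fano manifold of dimension $n\ge1$, and let $\hat c_1$ be quantum multiplication by $c_1=c_1(X)$ at $\mathbf q=\mathbf 1$. The quantum connection $z\partial_z-z^{-1}\hat c_1+\mu$ has the standard fundamental solution $S(z)z^{-\mu}z^{c_1}$. We study the flat section
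\[
s_X(z)=S(z)z^{-\mu}z^{c_1}\hG_X,\qquad \hG_X=\prod_{i=1}^n\Gamma(1+\delta_i),
\]
where the $\delta_i$ are the Chern roots of $TX$.

When $\hat c_1$ has a simple rightmost eigenvalue $\rho'$, Gamma conjecture I \cite{GGI} predicts that $e^{\rho'/z}s_X(z)$ grows at most polynomially as $z\to+0$. This is known for Grassmannians and flag varieties \cite{GGI,Chow}, threefolds of Picard number one \cite{GoZa}, projective complete intersections \cite{GaIr,SaSh,Ke}, del Pezzo surfaces \cite{HKLY} and Milnor hypersurfaces \cite{HKLS}. Galkin, Hu, Iritani, Ke, Li and Su \cite{GHIKLS} showed that it is false for $\bP_{\bP^m}(\cO\oplus\cO(m))$ when $m\ge4$ is even.

They proposed a replacement. Write the quantum period as $G_X(t)=\sum_d a_dt^d/d!$, and put $\TA=\limsup|a_d|^{1/d}$. This number is the \emph{A-model conifold value}. The strong form of their modified conjecture \cite[\S5.3]{GHIKLS} asserts that $s_X$ has the single exponent $\TA$ on a sector wider than a half-plane. It makes no assumption on the spectrum. They proved it for toric Fano manifolds by mirror symmetry, and observed that it holds whenever Conjecture $\cO$ and Gamma conjecture I both do.

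\subsection{Main result}
We prove this conjecture in general.

\begin{thm}\label{thm:main}
For every Fano manifold $X$ there is an $\epsilon>0$ such that $e^{\TA/z}s_X(z)$ is of moderate growth as $z\to0$ in the sector $|\arg z|<\pi/2+\epsilon$. Moreover,
\[
z^{n/2}\int_Xs_X(z)=\int e^{-u/z}\,d\nu(u)\qquad(z>0)
\]
for a positive measure $\nu$ whose support has minimum $\TA$.
\end{thm}

\begin{cor}
The number $\TA$ is an eigenvalue of $\hat c_1$. If $\hat c_1$ has a simple rightmost eigenvalue $\rho'$, then Gamma conjecture I holds for $X$ if and only if $\rho'=\TA$.
\end{cor}

The first assertion follows from the theorem by \cite[\S5.3]{GHIKLS}, and the second is immediate. Thus the dichotomy found in \cite[Theorem 1.1]{GHIKLS} for one family is an instance of a criterion valid for all Fano manifolds. The width of the sector matters. An estimate on the positive axis, or even on a half-plane, cannot exclude a contribution from a real eigenvalue larger than $\TA$, and the counterexamples above have such an eigenvalue.

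\subsection{The Gamma class and jet schemes}
Givental's loop space heuristic \cite{Giv} suggests that $\hG_X$ is a regularized inverse Euler class \cite{Lu,GaIr}, and that $\int_Xs_X$ is an equivariant volume of the space of holomorphic discs in $X$ \cite{CLZ}. We replace discs by $k$-jets on the anticanonical cone. Their volumes are positive, and $\hG_X$ appears as $k\to\infty$ through Euler's product formula.

Cutting a space of jets by a hypersurface gives a recursion with nonnegative coefficients. We show that solutions of the quantum differential equation obey the same recursion, up to one scalar term. Positivity then gives the Laplace representation. A uniform lower bound for the volumes shows that the measure is smooth to the right of its endpoint, and this gives the wide sector.

Several tools come from elsewhere. Cylinders in arc spaces are used as in \cite{ELM}, and convex bodies as in \cite{Ok,KK}. The probabilistic treatment of jet differentials is inspired by \cite{Dem}, and the differentiation argument in Lemma \ref{lem:fibre} by \cite{EKL}. The last step uses the theorem that the quantum connection is of exponential type \cite{PoSe,Chen}.

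\subsection*{Organization of the paper}
Section \ref{sec:prel} fixes notation. Section \ref{sec:boundary} describes degenerations of arcs, and Section \ref{sec:quantum} relates them to quantum cohomology. Section \ref{sec:estimates} contains the volume estimates. We pass to the limit in Section \ref{sec:limit} and prove Theorem \ref{thm:main} in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The quantum differential equation}
Put $t=1/z$ and $\theta=-t\,d/dt$. Let $\star_t$ be the quantum product with $\mathbf q^\beta=t^{c_1\cdot\beta}$. The equation
\begin{equation}\label{eq:qde}
\theta y=c_1\star_ty
\end{equation}
has the fundamental solution $E(t)t^{-c_1}$, where $E=z^\mu S(z)z^{-\mu}$ is entire and $E(0)=1$. We use the two solutions
\[
\bs(t)=z^\mu s_X(z)=E(t)t^{-c_1}\hG_X,\qquad \bg(t)=E(t)[\mathrm{pt}].
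\]
We have $\int_X\bg(t)=G_X(-t)$. The operator $c_1\star_t$ is self-adjoint and homogeneous, so the pairing of $\bs(t)$ with $(-1)^{\deg/2}\bg(-t)$ is constant, equal to $\pm1$. Hence
\begin{equation}\label{eq:pairing}
\|\bs(t)\|\,\|\bg(-t)\|\ge c\qquad(t>0).
\end{equation}

\subsection{Jets and cylinders}
Let $L=-K_X$ and $\hX=\Spec\bigoplus_mH^0(X,L^m)$. Embed $\hX$ in $\bA^N$ by generators $x_i$ of degrees $w_i\le\ell$, with homogeneous equations $\varphi=0$. The complement $X^\circ$ of the vertex is a principal $\bC^\times$-bundle over $X$. It carries a nowhere vanishing $(n+1)$-form $\Omega$ of degree one.

For $k\le\infty$, the symbol $J_k$ denotes jets in a variable $\zeta$ modulo $\zeta^{k+1}$. The space $\bA_k=J_k\bA^N$ has coordinates $x_{ij}$, where $x_i=\sum_jx_{ij}\zeta^j$. We give $x_{ij}$ the \emph{bidegree} $(w_i,j)$ and the \emph{level} $j/w_i$. The level of a point or of an irreducible subvariety is the least level of a coordinate that is nonzero on it. A power series $u$ acts by $u\cdot x=(u^{w_i}x_i)$. An arc on $\hX$ of finite level $a$ has $a\in\mathbb Z$ and equals $\zeta^a\cdot\gamma$ for an arc $\gamma$ on $X^\circ$, because $\bC^\times$ acts freely on $X^\circ$.

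Fix finitely many homogeneous vector fields $\xi$ on $\bA^N$ that are tangent to $\hX$ and span $TX^\circ$. For $j\ge1$, the field $\zeta^j\xi$ generates a $\mathbb G_a$-action on $\bA_k$, called a \emph{flow of order $j$}. It fixes the terms of order less than $j$ and translates the term of order $j$ by multiples of $\xi(x(0))$. The substitution $x=\zeta^a\cdot x'$ turns it into a flow of order $j+a\deg\xi$.

\begin{defn}
Let $V$ be a smooth projective variety. A \emph{cylinder of order at most $K$} is an irreducible closed subset $Z\subset J_KX\times V$ that is invariant under scaling of $\zeta$. We identify it with its preimages in higher jet spaces. Its codimension is $h(Z)$, and $Z_k\subset\bA_k\times V$ is the closure of its preimage in $J_kX^\circ\times V$. It is \emph{scalar} if $V$ is a point.

A \emph{cut} of $Z$ of type $(m,j,D)$ is an element $r\in\cO(\bA_K)\otimes H^0(V,\cO(D))$ of bidegree $(m,j)$, with $D$ zero or very ample, whose restriction to $Z_K$ is nonzero and invariant under the series $u$ with $u(0)=1$. It is \emph{basic} if it is a section of $L^m$, $m>0$, evaluated at $x(0)$.
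\end{defn}

Three cylinders will be important: the whole jet space $J$, the set $N_{x,K}$ of jets that are constant at $x\in X$ modulo $\zeta^{K+1}$, and the graph $\Delta$ of the projection to $V=X$. We write $\cl(Z)\in H^*(X\times V)$ for the equivariant class of $Z$, with the equivariant parameter set equal to $1$.

\subsection{Equivariant multiplicities}
Let $k<\infty$, and let $W\subset\bA_k\times V$ be irreducible and bihomogeneous. Give bidegree $(m,j)$ the weight $mp+j$. The equivariant multiplicity of $W$ is (see \cite{Br})
\[
M_W(p)=[W]\Big/\prod_{i,j}(w_ip+j)\in H_*(V)\otimes\mathbb Q(p).
\]
We order $H_*(V,\mathbb R)$ by the closed cone of effective classes. Fix a very ample $H$ on $V$ and put $|\beta|=\sum_i\int_\beta H^i$. On that cone this is comparable to a norm. We use three standard facts.
\begin{enumerate}
\item[(M1)] Degenerating $W$ by the diagonal torus writes $M_W$ as a sum of terms $\beta/\prod(w_ip+j)$. Here $\beta$ is effective, and only coordinates that are nonzero on $W$ occur. If $W$ has level $a$, then $M_W$ is therefore the Laplace transform of a positive measure for $\operatorname{Re}p>-a$, and $|M_W|$ is log-convex.
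\item[(M2)] If $r$ has type $(m,j,D)$ and is nonzero on $W$, then $(mp+j+D)M_W=M_{\dv(r|_W)}$.
\item[(M3)] The function $\int H^iM_W$ is the multiplicity of the push-forward to $\bA_k$ of a general linear section of $W$ of codimension $i$. We call these the \emph{scalar parts} of $W$.
\end{enumerate}

Put $\tM_W(p)=k!^{n+1}k^pM_W(p)$, and write $\tM_Z$ for $\tM_{Z_k}$. The space $J_kX^\circ/\bC^\times$ is an iterated affine bundle over $X$, with Chern roots $0,\delta_1,\dots,\delta_n$ in each weight $1,\dots,k$. By localization and Euler's product formula, the polar part of $\tM_Z$ at $p=0$ is
\begin{equation}\label{eq:euler}
\pr_{V*}\Big(\frac{\cl(Z)}{p-c_1}\,k^{c_1}\prod_{i=1}^n\prod_{j=1}^k\frac{j}{j+\delta_i}\Big)
\xrightarrow[k\to\infty]{}\pr_{V*}\frac{\cl(Z)\,\hG_X}{p-c_1}.
\end{equation}
The limit is nonzero. Indeed, $\cl(Z)$ is supported on the image of $Z$ in $X\times V$, its top term is a positive multiple of that image, and $c_1$ is ample.

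\section{The boundary of a cylinder}\label{sec:boundary}

\subsection{Regular arcs}
A jet or arc $x$ over a $\bC$-algebra $R$ is \emph{$e$-regular} if $\zeta^e\in(x_1,\dots,x_N)$, where $e\ge1$ is at most the order of the jet. An arc is \emph{regular} if it is $e$-regular for some $e$.

\begin{lemma}\label{lem:newton}
There is a constant $C_0\ge\ell$ such that the following hold for every $e$-regular $x\in R[\![\zeta]\!]^N$ and every $K\ge C_0e$.
\begin{enumerate}
\item If $\varphi(x)\equiv0\bmod\zeta^{2K}$, then $x$ is congruent modulo $\zeta^{K+1}$ to an arc on $\hX$.
\item Suppose that $\varphi(x)=0$, and put $\cT=\ker d\varphi_x\subset R[\![\zeta]\!]^N$. There is a projector $\Pi=1-\Lambda\,d\varphi_x$ onto $\cT[\zeta^{-1}]$, where $\Lambda$ has poles of order at most $K/4$. There is also an automorphism $\Theta(\delta)=\delta+O(\zeta^{-K/2}\delta^2)$ of the scheme $\zeta^{K+1}R[\![\zeta]\!]^N$ such that $\varphi(x+\Theta\delta)$ and $d\varphi_x(\delta)$ differ by an invertible matrix.
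\end{enumerate}
\end{lemma}

\begin{proof}
Since $\hX$ is smooth away from the vertex, (1) is \cite[Lemme 1]{Elk}. On the affine variety $\{(x,y):x\in\hX,\ \sum x_iy_i=1\}$ the matrix $d\varphi$ has constant rank, so it has a generalized inverse with polynomial entries. Our arc gives a point of this variety over $R(\!(\zeta)\!)$ at which $y$ has poles of order at most $e$. This gives $\Lambda$, with poles of order $O(e)$.

For $\delta\in\cT[\zeta^{-1}]$ of order at least $K/2$, Newton's iteration gives a power series $\phi(\delta)\in\ker\Pi$, of second order in $\delta$, with $\varphi(x+\delta+\phi(\delta))=0$. Put $\Theta\delta=\delta+\phi(\Pi\delta)$. Then
\[
\varphi(x+\Theta\delta)=(d\varphi_x+O(\zeta^{K/2}))(1-\Pi)\delta=(1+O(\zeta))\,d\varphi_x(\delta).\qedhere
\]
\end{proof}

Now let $R$ be a discrete valuation ring, and let $x$ be a $K$-jet over $R$ of generic level $0$ and special level $a\ge1$. Suppose that $x$ extends to an $e$-regular arc on $\hX$ over some discrete valuation ring dominating $R$, with $K\ge C_0e$. For $5K\le k\le\infty$, let $P_k\subset\bA_k\times\Spec R$ be the closure of the scheme of $k$-jets on $X^\circ$ that extend the generic fibre of $x$.

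\begin{lemma}\label{lem:fibres}
\begin{enumerate}
\item After the above extension of $R$, the scheme $P_k$ is an affine space.
\item The special fibre of $P_\infty$ is $\zeta^a\cdot\Sigma$. Here $\Sigma\subset J_\infty X^\circ$ is smooth, is defined by conditions of order at most $2K$, and has codimension $(n+1)(K+1)-a$.
\item For finite $k$, the special fibre of $P_k$ contains the truncation of $\zeta^a\cdot\Sigma$. The two have the same image in $\bA_{k-K}$, and the former has affine-linear fibres over $\bA_{k-2K}$.
\item Suppose that $R$ is a valuation ring of the function field of a subvariety of $J_KX^\circ\times V$ of codimension $h$, with $x$ tautological. Then the image of $\Sigma$ in $J_{2K}X^\circ\times V$ has codimension at least $h+1-a$. If equality holds, then $R$ is divisorial and $\Sigma$ is generically finite over its image.
\end{enumerate}
\end{lemma}

\begin{proof}
Closure commutes with flat base change, so for (1)--(3) we may assume that $x$ is an arc over $R$. In the coordinate $\delta$ of Lemma \ref{lem:newton}, the scheme $P_k$ is the saturated submodule $\{d\varphi_x(\delta)\equiv0\bmod\zeta^{k+1}\}$. Each of its elements is congruent to $\Pi\delta\in\zeta^{K+1}\cT$ modulo $\zeta^{k-K+1}$, and $\Theta$ is affine-linear in the last $2K$ coefficients. This proves (1) and (3).

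The module $\cT$ is reflexive over the regular local ring $R[\![\zeta]\!]$ of dimension two, so it is free. The punctured spectrum maps to $X^\circ$, so $\Omega$ takes a unit value on a basis of $\cT$. The reduction $\overline\cT$ is thus a lattice in the tangent space along $\bar x=\zeta^a\cdot\gamma$, and it contains $\zeta^{K/2}\ker d\varphi_{\bar x}$ by the bound on $\Pi$. Since $\Omega$ has degree one, $\zeta^{-a}\cdot\overline\cT$ has index $-a$ relative to $\gamma^*TX^\circ$. The tangent space of $\Sigma$ is $\zeta^{K+1}$ times this lattice, which proves (2). Finally, (4) follows from (2), because the residue field of $R$ has smaller transcendence degree than its fraction field.
\end{proof}

\subsection{The codimension estimate}
The codimension of a point of $J_\infty X\times V$ is the supremum of the codimensions of its truncations.

\begin{lemma}\label{lem:valuation}
Let $Z$ be a cylinder, $h=h(Z)$, and $\cO$ a valuation ring. Suppose that $x\in Z_\infty(\cO)$ has generic level $0$ and special fibre $\zeta^a\cdot\gamma$, where $a\ge1$. Then the image of $\gamma$ in $J_\infty X\times V$ has codimension at least $h+1-a$. If equality holds, then one of the following is true:
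\begin{enumerate}
\item[(i)] $x$ is regular;
\item[(ii)] $a=1$, and the image of $x$ in $J_\infty X\times V$ is an $\cO$-point whose closed point is the generic point of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction on $a$ that specialization changes the codimension by at least $1-a$.

Suppose first that $x$ is regular. After multiplying $x$ by a generic unit, we may compute codimensions in $J_\infty X^\circ\times V$. A truncation of $x$, together with the relation expressing regularity, is a point of a scheme of finite type. There the same specialization is realized by a discrete valuation ring. Lemmas \ref{lem:newton}(1) and \ref{lem:fibres}(4) give the inequality.

In general, let $\varpi$ generate the ideal of the coefficients of level less than $a$. Put $\mathfrak q=\sqrt{(\varpi)}$ and $\mathfrak p=\bigcap_i(\varpi^i)$. The level of $x$ is $a$ at $\mathfrak q$ and is some $a'<a$ at $\mathfrak p$. Extend the rank one valuation ring $(\cO/\mathfrak p)_{\mathfrak q}$ to one with complete algebraically closed fraction field. The components of $x$ then have finitely many common zeros in the open unit disc. Removing them gives $x=\zeta^{a'}q(\zeta)\cdot x''$, where $q$ is a distinguished polynomial of degree $b$. The quotient by the ideal $(x'')$ is a finite torsion module, so $x''$ is regular. Its special level is $a''=a-a'-b$.

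Apply the induction hypothesis to $\cO_{\mathfrak p}$ and the regular case to $x''$. Specializations at constant level do not decrease the codimension. Hence the total change is at least
\[
-a+b+[a'>0]+[a''>0],
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. Since $b+a''\ge1$, this is at least $1-a$.

Equality forces $a'=0$, and either $b=0$ or $(b,a'')=(1,0)$. In the second case the jet in $X$ stays integral throughout, which gives (ii). In the first case a fixed power $\varpi^i$ kills every module $Q=\cO[\zeta]/(\zeta^j,x)$ modulo $\mathfrak p$. So $\varpi^iQ\subset\varpi^{i+1}Q$, and $\varpi^iQ=0$ by Nakayama's lemma. As $\zeta^{\ell a}Q\subset\varpi Q$, this gives (i).
\end{proof}

For $a\ge1$ put $\partial_aZ=\{\gamma:\zeta^a\cdot\gamma\in Z_\infty\}$. If $Z$ has order $K$, this set is invariant under units and under flows of order greater than $K+Ca$. It is therefore a finite union of cylinders of order at most $K+Ca$. The same applies to the decreasing sets $\{\gamma:\zeta^a\cdot\gamma\in Z_k\}$, so they equal $\partial_aZ$ for large $k$. Lemma \ref{lem:valuation} gives
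\begin{equation}\label{eq:codim}
\codim\partial_aZ\ge h(Z)+1-a.
\end{equation}

A component $Z'$ that attains this bound is \emph{critical}. For such a component, let $\cR(Z',a)$ be the set of normalized discrete valuations $v$ of $\bC(Z_\infty)$ that are centred at the generic point of $\zeta^a\cdot Z'$ and have a regular tautological arc.

By Lemma \ref{lem:fibres}, for large $K$ such a $v$ restricts to a divisorial valuation ring $R$ of $\bC(Z_K)$, and $v$ is the order along the special fibre of $P_\infty$. Conversely, every $R$ as in that lemma whose $\Sigma$ dominates $Z'$ arises in this way. Let $d_v$ be the degree of $\Sigma$ over the preimage of $Z'$ in $J_\infty X^\circ\times V$. For a cut $r$ put
\begin{equation}\label{eq:lambda}
\lambda_r(Z',a)=\sum_{v\in\cR(Z',a)}v(r)\,d_v .
\end{equation}
For $a=0$, let $\lambda_r(Z',0)$ be the multiplicity of $Z'$ in $\dv(r|_Z)$. In all cases $h(Z')=h(Z)+1-a$.

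\section{Cylinders and quantum cohomology}\label{sec:quantum}

\begin{prop}\label{prop:quantum}
The sets $\cR(Z',a)$ are finite. Each cylinder has a class $\alpha_Z=\sum_d\alpha_{Z,d}t^d$, with $\alpha_{Z,d}\in H^{\le2(h(Z)-d)}(X\times V)$ and $\alpha_{Z,0}=\cl(Z)$, compatible with push-forward in $V$. For any solution $y$ of \eqref{eq:qde} and any cut $r$ of type $(m,j,D)$, the functions $y_Z=\pr_{V*}(\alpha_Z\,y)$ satisfy
\begin{equation}\label{eq:exact}
(m\theta+j+D)\,y_Z=\sum_{Z',a}\lambda_r(Z',a)\,t^a\,y_{Z'}.
\end{equation}
\end{prop}

\begin{proof}
We use rational Chow groups of Artin stacks \cite{Kr}, \cite[Appendix B]{BS} and virtual pull-backs \cite{Man}, equivariantly for scaling of $\zeta$. We omit the factor $V$ from the notation. Put $h=h(Z)$, fix $A>h$, and take $K$ large.

\smallskip\noindent\emph{Step 1: construction.}
Let $\mathfrak M$ be the smooth stack of genus zero prestable curves $\cC$ with a degree one map to $\bP^1$, marked points over $0$ and $\infty$, and nonnegative integer weights on the vertical components. We require the total weight to be at most $A$, and vertical components of weight zero to have at least three special points.

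Let $\cC_K\subset\cC$ be the derived zero locus of $\zeta^{K+1}$. It is proper and of finite Tor-amplitude over $\mathfrak M$. Hence maps $f\colon\cC_K\to X$ form a derived Artin stack with relative tangent complex $R\Gamma(\cC_K,f^*TX)$ \cite[Theorem 5.1.1]{HLP}. Let $\cY$ be the classical open substack on which the weights over $0$ are the $L$-degrees. It is of finite type and has affine stabilizers. The locus with no vertical component over $0$ is $\mathfrak M^0\times J_KX$, with $\mathfrak M^0$ irreducible. Let $\overline Z\subset\cY$ be the closure of $\mathfrak M^0\times Z$.

Let $G_d$ be the space of stable maps to $X\times\bP^1$ of $L$-degree $d$ and degree one over $\bP^1$, with marked points over $0$ and $\infty$ and vertical degree at most $A$. It is proper for $d\le A$. The restriction map $\rho_d\colon G_d\to\cY$ has a perfect relative obstruction theory, given by $R\Gamma(\cC,f^*TX\otimes\cO_{\bP^1}(-K-1))$. Define
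\[
\alpha_{Z,d}=\ev_{\infty*}\rho_d^![\overline Z]\qquad(d\le A).
\]
This equivariant class has codimension $h-d$.

Let $\mathbf D$ be the effective divisor on the universal curve in which the vertical subcurve beyond each node is counted with its weight. The bundle $f^*L(\mathbf D)$ has degree zero on vertical components, so it descends from $\cC_K$ to $\{\zeta^{K+1}=0\}$. Let $P$ be its fibre at $0$. The sections $x_i$ give a map $\cY\to[\bA_K/J_K\bC^\times]$. A point with weight $a$ over $0$ and jet $\gamma$ on the main component is sent to $\zeta^a\cdot\gamma$. In particular, $r$ has divisor class $mP+j+D$ on $\overline Z$.

On $G_d$, comparing the fibres at $0$ and $\infty$ gives
\[
P=\ev_\infty^*c_1-d+\sum_bb\,[\mathcal D_b],
\]
where $\mathcal D_b$ is the boundary divisor with a subcurve of degree $b$ over $\infty$. Formally locally, $\cY$ is the product of its part over $0$ and the smooth deformation space of the curve away from $0$. The closure $\overline Z$ is pulled back from the first factor. So $\rho_d^![\overline Z]$ restricts on $\mathcal D_b$ to the fibre product over $X$ of $\rho_{d-b}^![\overline Z]$ and $[\overline{\mathcal M}_{0,2}(X,b)]^{\rm vir}$. By the divisor axiom,
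\begin{equation}\label{eq:P}
\sum_dt^d\ev_{\infty*}\big(P\cap\rho_d^![\overline Z]\big)=(\theta+c_1\star_t)\,\alpha_Z .
\end{equation}

\smallskip\noindent\emph{Step 2: a relation with undetermined coefficients.}
Let $Q_d$ be the projectivized space of solutions of $\varphi(x)=0$ with $\deg x_i\le w_id$. A point of $Q_d$ is a map $\bP^1\to X$ together with a divisor of base points. Let $q\colon G_d\to Q_d\times X$ be the natural map, with second component $\ev_\infty$. We claim that
\begin{equation}\label{eq:relation}
q_*\rho_d^!\dv(r|_{\overline Z})=\sum_{Z',a}\lambda'(Z',a)\;\zeta^a\cdot q_*\rho_{d-a}^![\overline{Z'}]
\end{equation}
for rational numbers $\lambda'$ independent of $d$. The sum runs over the components of $\dv(r|_Z)$ and the critical components. The equality holds with support in the preimage of $S=Z_K\cap\{r=0\}$.

Take any class of codimension $h+1$ on the preimage of $S$ in $\cY$. On $\mathfrak M^0\times J_KX$ its support has codimension at least $h+1$, so there it is a combination of fundamental classes. After subtracting their closures, we are left with classes pushed forward from the divisors where a subcurve $B$ of degree $a\ge1$ splits off over $0$.

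On $B$, the derived zero locus of $\zeta^{K+1}$ is the trivial square-zero extension by $\cO_B[1]$. So this divisor is a torsor over $\overline{\mathcal M}_{0,2}(X,a)\times_X\cY$ under the vector bundle stack associated with $R\Gamma(B,f^*TX(-\text{node}))$. Here the weight bound for $\cY$ is $A-a$. Our support is the full preimage of $\{x:\zeta^a\cdot x\in S\}$, and pull-back along such a torsor is surjective on Chow groups.

Descend the class and push it forward to $\cY$. Virtual pull-back is functorial and commutes with proper push-forward, so this replaces $q_*\rho_d^!$ by $\zeta^a\cdot q_*\rho^!_{d-a}$. The new class has codimension $h+1-a$, and by \eqref{eq:codim} we can repeat the argument. This proves \eqref{eq:relation}.

The same argument kills any class of codimension $h$ that lies over $Z_K$ and vanishes on $\mathfrak M^0\times J_KX$, because $\partial_aZ$ has no component of codimension $h-a$. Comparing $[\overline Z]$ at order $K+1$ with the virtual pull-back from order $K$, we see that $\alpha_Z$ is independent of large $K$. By \eqref{eq:P}, it remains to show that $\lambda'=\lambda_r$. This is clear for $a=0$.

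\smallskip\noindent\emph{Step 3: testing on very free curves.}
Call $f\colon\bP^1\to X$ \emph{$K'$-free} if $H^1(f^*TX(-K'))=0$. For every $K'$, every jet lies on such a curve \cite{HT}. Fix $K'\gg K+A$. Let $U\subset Q_d$ be the interior of the locus with at most $A$ base points and $K'$-free underlying map.

Every point with at most $A$ base points and sufficiently free underlying map lies in $U$. Indeed, if $TX\otimes L^b$ is globally generated, then $f^*TX(-b\mathbf D)$ is globally generated on vertical components, and semicontinuity applies.

Let $Z^Q\subset U$ be the closure of the set of maps without base points whose jet lies in $Z$. Consider the points of $U$ over $Z_K$ with a base point of order $a$ at $0$ and base points of orders $b_i$ elsewhere. They form a set of dimension at most
\[
\dim Z^Q-[a>0]-\sum_i(b_i-1),
\]
by \eqref{eq:codim}. On the image of $G_d$, each $b_i=1$ imposes one more condition, since rational curves of $L$-degree one do not cover $X$. Thus $\rho_d^![\overline Z]$ pushes forward to $[Z^Q]$ on $U$.

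The same count shows that the preimage of $S$ in $U$ has dimension at most $\dim Z^Q-1$. So \eqref{eq:relation} becomes an equality of cycles:
\begin{equation}\label{eq:cycles}
\dv(r|_{Z^Q})=\sum\lambda'(Z',a)\,[\zeta^a\cdot Z'^Q]\quad\text{on }U.
\end{equation}
We now pass to affine cones. Let $\eta$ be the generic point of a component of $\zeta^a\cdot Z'^Q$ consisting of sufficiently free curves. Then $\lambda'(Z',a)$ is the sum, over the branches of $Z^Q$ at $\eta$, of the order of $r$ times the residue degree.

Let $v\in\cR(Z',a)$, and take $R$ and $P_\infty$ as in Section \ref{sec:boundary}, at some large order $K_1$. A deformation of a point of $Q_d\cap P_\infty$ consists of a deformation away from $\zeta=0$ and a deformation of $\delta\in\zeta^{K_1+1}\cT$ that agree on the punctured disc. Each is unobstructed. The obstruction to gluing lies in $H^1$ of the tangent bundle along the curve, modified at $0$ by the lattice $\zeta^{K_1+1}\overline\cT$. It vanishes for sufficiently free curves.

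So $Q_d\cap P_\infty$ is smooth over $R$ above $\eta$, and its special fibre consists of the curves with arc in $\Sigma$. The branches that restrict to $R$ therefore contribute exactly $v(r)d_v$. Hence $\lambda'$ bounds every finite partial sum of \eqref{eq:lambda}. Taking $r$ basic shows that $\cR(Z',a)$ is finite. Let all its members be $e$-regular.

Conversely, the arc of any branch at $\eta$ is regular, since its generic fibre has no base points. Apply flows of high order with generic parameters. This preserves $Z$ and the exponent of regularity, and makes the special fibre generic in $Z'$. By the inequality in the proof of Lemma \ref{lem:valuation}, the generic fibre is then generic in $Z$. We obtain a member of $\cR(Z',a)$, so the original branch is $e$-regular. Its restriction to $\bC(Z_{K_1})$ is thus one of the rings $R$ above. Hence $\lambda'=\lambda_r$.
\end{proof}

Fix $m$ with $L^m$ very ample, and choose a basic cut $r$ of degree $m$ for each cylinder. If $\lambda=\lambda_r(Z',a)/m$ is nonzero, we speak of a \emph{step} $Z\to Z'$ of level $a$ and weight $\lambda$. A \emph{chain} is a sequence of steps, and its level is the sum of their levels. A step of level zero lowers the dimension of the image in $X$, so at most $n$ such steps are consecutive.

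\begin{lemma}\label{lem:return}
There is a chain from $N_{x,K}$ to $J$. For fixed $K$, its level and the orders and exponents of regularity that occur in it can be bounded independently of $x$.
\end{lemma}

\begin{proof}
Compose a very free curve through $x$ with $\zeta\mapsto\zeta^{K+1}$. The resulting curve, of degree $b$ say, has its jet at $0$ in $N_{x,K}$, and its deformations fixing this jet move the point at $\infty$ freely. Attach there a very general, sufficiently free curve $\gamma$. Smoothing the node with the jet fixed is unobstructed. Thus $\zeta^b\cdot\gamma$ lies on $N_{x,K}^Q$.

Take $A\ge b$. By \eqref{eq:cycles}, this point lies on $\zeta^a\cdot Z'^Q$ for some step to $Z'$. Continue until the level is $b$. The last cylinder contains $\gamma$, so it is $J$.

The chain is given by finitely many algebraic data. Construct it over the geometric generic point of a subvariety of $X$ and spread out. Noetherian induction then gives the uniform bounds.
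\end{proof}

\section{Estimates for multiplicities}\label{sec:estimates}

\subsection{A convexity inequality}
Let $N\subset\bA_k$ lie over a point of $X$, with level zero part $\bC^\times\times\bA^{l}$, where $\bA^l$ has coordinates of bidegrees $(0,j_i)$ with $j_i>0$. The Okounkov cone of $\cO(N)$ for the lexicographic valuation has the form $\{(m,y):y\ge0,\ m\ge G_N(y)\}$. Let the $y_i$ be independent exponential variables with means $1/j_i$. Counting lattice points \cite{KK} gives
\[
\Phi_N(p):=p\,M_N(p)\prod_ij_i=\bE\,e^{-pG_N}.
\]

\begin{lemma}\label{lem:PL}
Suppose that an invariant open subset of $W\subset\bA_k$ is $\bC^\times\times W_0\times\bA^l$, where $W_0$ is affine, is graded by bidegrees $(0,j)$ with $j\ge0$, and has a fixed point $o$. Let $N$ be the closure of $\bC^\times\times\{o\}\times\bA^l$. Then for $p,p'>0$,
\[
M_W(p+p')\ge\Big(\frac p{p+p'}\Big)^{\dim W_0+1}M_W(p)\,\Phi_N(p').
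\]
\end{lemma}

\begin{proof}
Take eigen-coordinates at a fixed point over $o$ in an equivariant resolution of $W_0$, followed by the coordinates of $\bA^l$. The lexicographic valuation gives an Okounkov cone of triples $(m,s,y)$ with $y\ge0$. It contains the points $(G_N(y),0,y)$. The weight of a triple is $pm+\mathrm{wt}(s)+\sum j_iy_i$, where $\mathrm{wt}$ is linear and nonnegative on the cone.

Let $v_p(y)$ be the integral of $e^{-pm-\mathrm{wt}(s)}$ over the fibre above $y$. Then $M_W(p)=\bE v_p/\prod j_i$. With $\varepsilon=p/(p+p')$, convexity of the cone gives
\[
v_{p+p'}(\varepsilon y+(1-\varepsilon)y')\ge\varepsilon^{\dim W_0+1}\,v_p(y)\,e^{-p'G_N(y')}.
\]
The law of $y$ is log-concave. The lemma follows from the Pr\'ekopa--Leindler inequality and Jensen's inequality $(\bE f^{1/\varepsilon})^{\varepsilon}\ge\bE f$.
\end{proof}

\subsection{A lower bound from free curves}
\begin{lemma}\label{lem:fibre}
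Let $1\le K\le k$, and let $N_x\subset\bA_k$ be the closure of the set of jets on $X^\circ$ over $x$ that are constant modulo $\zeta^{K+1}$. Then $\Phi_{N_x}(p)\ge\frac14(cK/k)^p$ for $p>0$, where $c$ depends only on $X$.
\end{lemma}

\begin{proof}
Write $G_x=G_{N_x}$. It suffices to show that $\Prob(G_x\le\log(k/K)+C)\ge\frac14$.

Suppose first that $x$ is very general, so that every rational curve through it is free \cite[II.3.11]{Kol}. Let $W\subset N_x$ be irreducible and bihomogeneous, of level zero and dimension $i+1\ge2$. We claim that some coordinate of level at least
\[
b_i=\max\{K/\ell,\ \min\{i,\varepsilon k\}\}
\]
is nonzero on $W$, where $\varepsilon>0$ is a small constant.

The bound $K/\ell$ is clear. If all coordinates of level at least $b$ vanish, where $b\le\varepsilon k$, then the points of $W$ are polynomials satisfying $\varphi=0$ exactly. A general one consists of a curve through $x$ of some degree $d$ and a polynomial factor of degree less than $b-d$. By freeness, $\dim W<b+1$. This proves the claim.

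Cut by such a coordinate using (M2), discard the components of positive level, and repeat. Discarding decreases the inverse Laplace transform and preserves the residue at $p=0$. Hence $G_x$ is stochastically dominated by a sum of independent exponential variables with means $1/b_i$, $1\le i\le(n+1)k$. This sum has mean at most $\log(k/K)+C$ and bounded variance. So $\Prob(G_x\le\Lambda)\ge\frac12$ for some $\Lambda=\log(k/K)+C$.

Now let $x$ be arbitrary. Choose a smooth curve $B$, from a bounded family, through $x$ and a very general point. Let $\cE_j$ be the vector bundle on $B$ of functions of bidegree $(0,j)$ on the jets in question. For small $\delta>0$ put $m=\lfloor\Lambda/\delta\rfloor$, and let $\cE'_j\subset\cE_j\otimes L^m$ be the subsheaf generated by $\cO(\bA_k)$. We sum over $j$ with weights $e^{-\delta j}$, normalized so that the $\cE_j$ have total rank one. Then the $\cE'_j$ have total rank at least $\frac12-o(1)$ as $\delta\to0$.

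Filter $(TX^\circ/\bC^\times)|_B$ by line bundles of bounded degrees $d_i$, so that $\sum d_i=L\cdot B$. Then $\cE_j\otimes L^m$ is filtered by line bundles, one for each monomial. Their degrees are
\[
m\,L\cdot B-\sum_i\sum_{K<l\le k}d_i\,y_{il},
\]
where the $y_{il}$ are the exponents. With our weights, $\delta$ times this number has bounded mean and variance. So the positive parts of these degrees total at most $C/\delta$.

This bounds the total degree of the saturations of the $\cE'_j$. As $\deg\cE_j'\ge0$, it also bounds the total of their elementary divisors at $x$. Therefore the elementary divisors that are at most $s=\lceil4C/\delta\rceil$ account for a total rank of at least $\frac14-o(1)$.

Choose a vector field on $\hX$ of bounded degree $b$ that is tangent to the cone over $B$ and nonzero in the direction of $B$ at $x$. We may assume that $L^b$ is globally generated. The induced derivation of bidegree $(b,0)$ preserves our family of jets and lowers each positive order of vanishing at $x$ by exactly one. Applying it at most $s$ times shows that functions of degree $m+bs$ span a proportion at least $\frac14-o(1)$ of the fibres at $x$. Letting $\delta\to0$, we get $\Prob(G_x\le\Lambda+4bC+1)\ge\frac14$.
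\end{proof}

\subsection{Subvarieties of high level}
Call an irreducible bihomogeneous $W\subset\bA_k\times V$ \emph{$K$-admissible} if $\varphi(x)\equiv0\bmod\zeta^{k-K+1}$ on it, and it is invariant under units and under flows of order greater than $K$.

Suppose that $K$ and the level $a$ of $W$ are at most a small multiple of $k$. The leading terms then give a point of $X^\circ$, so $a$ is an integer. The \emph{shift} $W'=\{x:\zeta^a\cdot x\in W\}$ has level zero and is $(K+Ca)$-admissible. We have
\begin{equation}\label{eq:shift}
M_W(p)=M_{W'}(p+a)\prod_i\prod_{k<j\le k+w_ia}(w_ip+j).
\end{equation}
If $W$ lies over the origin of $\bA_k$, we assign it the level $k$.

\begin{lemma}\label{lem:tail}
For every $C_1$ there is a $c>0$ with the following property. Let $W$ be $K$-admissible of level $a$, and suppose that $-\frac12\le p\le k$, $p+a\ge\frac12$ and $K\le C_1(p+a)$. Then
\[
|\tM_W(p+1)|\ge c\,(p+a)\,|\tM_W(p)|.
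\]
\end{lemma}

\begin{proof}
By (M3) we may assume that $V$ is a point. Put $s=p+a$, and let $\varepsilon$ be small. If $s\ge\varepsilon k$, then (M1) gives $M_W(p+1)\ge(1+1/s)^{-N(k+1)}M_W(p)$, which suffices.

Otherwise the shift $W'$ is $K'$-admissible for some $K'\le k/3$ comparable to $s$. Over a small affine open subset of $X$, choose \'etale coordinates on $X^\circ$ and a frame consisting of our vector fields. The flows of orders $K'<j\le k-K'$ act triangularly on the coefficients of these coordinates in the same range. So they identify an open subset of $W'$ with $\bC^\times\times W_0\times\bA^l$, where $\bC^\times\times W_0$ is the locus on which those coefficients vanish. We have $\dim W_0\le CK'$.

The variety $N$ of Lemma \ref{lem:PL} projects birationally to the variety of Lemma \ref{lem:fibre} in $\bA_{k-K'}$, so its multiplicity is at least as large. These two lemmas give $M_{W'}(s)\ge(cs/k)^{s/2}M_{W'}(s/2)$. By log-convexity, $M_{W'}(s+1)\ge(cs/k)M_{W'}(s)$. Now use \eqref{eq:shift}.
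\end{proof}

\section{The Gamma class as a limit}\label{sec:limit}

\subsection{The recursion at finite order}
\begin{prop}\label{prop:finite}
Fix a cylinder $Z$, a cut $r$ of type $(m,j,D)$, and $A>h(Z)$. For large $k$ and bounded $p>0$ we have, up to a factor $1+O(1/k)$ in each term,
\[
(mp+j+D)\tM_Z(p)=\sum\lambda_r(Z',a)\tM_{Z'}(p+a)+m\kappa_k\tM_Z(p+1)+E_k(p)+R_k(p).
\]
All terms are nonnegative, and:
\begin{enumerate}
\item $\kappa_k=\kappa_k(Z)$ does not depend on $r$ or $A$;
\item $E_k$ is a combination, with coefficients independent of $p$, of functions $\tM_{Z'}(p+a)$ with $a\le A$, with $Z'$ of bounded order, and with $h(Z')+a\ge h(Z)+2$;
\item $|R_k(p)|\le C|\tM_Z(p+1)|/A$, with $C$ independent of $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply (M2) to $Z_k$. The components of level zero give the terms with $a=0$. The others are admissible, and we treat them by the following rule.

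A variety of positive level is shifted, unless the accumulated level would exceed $A$, in which case it is put into $R_k$. A variety of level zero that is not contained in $J_k\hX\times V$ is cut by the first coefficient of $\varphi(x)$, ordered by the power of $\zeta$, that is nonzero on it. This coefficient is semi-invariant, so the components are admissible again.

The process stops after boundedly many steps. What remains are varieties $Z'_k$, for cylinders $Z'\subset\partial_aZ$ of bounded order. Each factor introduced by (M2) or \eqref{eq:shift} is $k^{\pm1}(1+O(1/k))$. Lemma \ref{lem:tail} gives $|R_k(p)|\le(C/A)|R_k(p+1)|$, and hence (3). The cylinders that are not critical form $E_k$.

Let $Z'$ be critical of level $a$. Applying \eqref{eq:codim} twice shows that $Z'$ cannot arise from a component of $\dv(r)$ of smaller positive level. So its coefficient is a sum over the prime divisors $v$ of the normalization of $Z_k$ that have level $a$ and dominate $Z'$. Each contributes $v(r)$ times a number independent of $r$. Counting dimensions, the process adjoins $a$ more variables than it makes cuts. It thus produces the factor $k^a$, which is absorbed in the normalization $\tM$.

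Choose $e$ such that every member of $\cR(Z',a)$ is $e$-regular. Suppose that $v$ is $e$-regular, and restrict it to a valuation ring $R$ of $\bC(Z_K)$, with $K\ge C_0e$ fixed. Lemmas \ref{lem:newton} and \ref{lem:fibres} apply. For dimension reasons, $v$ is the order along the special fibre of $P_k$. Conversely, each member of $\cR(Z',a)$ gives such a divisor, by Lemma \ref{lem:fibres}(3),(4).

By Lemma \ref{lem:fibres}(3), the shift of this special fibre is a family of affine-linear spaces over the truncation of $\Sigma$ at order $k-2K$. Each of them contains the corresponding fibre of $J_kX^\circ$, and the coefficients of $\varphi$ are affine-linear on it. So all our cuts are transversal there, and $v$ contributes $v(r)d_v$. Together these divisors give $\lambda_r(Z',a)$.

We claim that for large $k$ any other $v$ has $a=1$ and $Z'=Z$, and is trivial on the function field of $Z\subset J_KX\times V$. Otherwise take counterexamples with $k\to\infty$ and form the ultraproduct of their valuation rings. It carries a point of $Z_\infty$ for which equality holds in Lemma \ref{lem:valuation} and (ii) fails. So almost all the counterexamples are $e'$-regular for a single $e'$. As above, they come from $\cR(Z',a)$ and are $e$-regular, a contradiction.

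For these remaining divisors, $v(r)$ is $m$ times the order of a fibre coordinate of $X^\circ\to X$. They give the term $m\kappa_k\tM_Z(p+1)$.
\end{proof}

\subsection{Passage to the limit}
A chain from $N_{x,K}$ to $J$ of level $b$ has $b-n(K+1)$ steps. Keep only the terms of Proposition \ref{prop:finite} that belong to the chain of Lemma \ref{lem:return}. For bounded $p>0$ and large $k$ we obtain
\begin{equation}\label{eq:return}
\tM_J(p+b)\le C\,p\,(p+1)^{b-n(K+1)-1}\,\tM_{N_{x,K}}(p).
\end{equation}
The constant $C$ depends only on $K$. The threshold for $k$ is independent of $x$, because the terms we kept require only that $k$ be large compared with the orders and exponents of regularity.

A scalar cylinder $Z$ is reached from $J$ by taking components of $h(Z)$ successive cuts. So (M2) gives
\begin{equation}\label{eq:upper}
\tM_Z(p)\le C_Z(p+1)^{h(Z)}\tM_J(p).
\end{equation}

Take $K=0$ and let $p\to0$ in \eqref{eq:return}. By \eqref{eq:euler}, $\tM_J(b)$ is bounded in $k$. Alternating \eqref{eq:return} and \eqref{eq:upper} bounds $\tM_J$ at all multiples of $b$. Lemma \ref{lem:tail} and log-convexity then bound it at every $p\ge\frac12$. By \eqref{eq:upper} and (M3), the same holds for every $\tM_Z$.

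Make $n+1$ successive basic cuts of the level zero components. This writes $p^{n+1}\tM_Z$ as a combination of functions $p^i\tM_W$, with $W$ admissible of level at least one. Lemma \ref{lem:tail} with $p=-\frac12$ shows that $p^{n+1}\tM_Z(p)$ is locally bounded on $\operatorname{Re}p\ge-\frac12$, uniformly in $k$.

Fix a nonprincipal ultrafilter, and let $\sM_Z$ be the limit of $\tM_Z$ along it. Put $\sM=\sM_J$. The function $\sM_Z$ is meromorphic on $\operatorname{Re}p>-\frac12$ and has the nonzero polar part \eqref{eq:euler}. By (M1),
\[
\sM_Z(p)=\int_0^\infty t^pF_Z(t)\,\frac{dt}t\qquad(\operatorname{Re}p>0)
\]
for a nonnegative $H_*(V)$-valued distribution $F_Z$.

\begin{lemma}\label{lem:harnack}
For each $K$ there is a $c>0$ such that, for $p\ge1$, $k\ge k(K,p)$, and all scalar cylinders $Z$ of order at most $K$,
\[
\tM_Z(p)\ge c\,p^{h(Z)-1/2}\,\tM_J(p)\,\tM_Z(\tfrac12).
\]
\end{lemma}

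\begin{proof}
Apply Lemma \ref{lem:PL} with $W_0$ an open subset of $Z\subset J_KX$ and with $N=(N_{x,K})_k$. This gives
\[
\tM_Z(p)\ge c\,p^{h(Z)-n(K+1)}\,\tM_Z(\tfrac12)\,\tM_{N_{x,K}}(p-\tfrac12).
\]
By \eqref{eq:return}, the last factor is at least $c\,p^{n(K+1)-b}\tM_J(p+b-\frac12)$. By Lemma \ref{lem:tail} and log-convexity, $\tM_J(p+b-\frac12)\ge c\,p^{b-1/2}\tM_J(p)$.
\end{proof}

\begin{prop}\label{prop:limit}
There is a constant $\kappa\ge0$ such that, for every cylinder and every cut,
\begin{equation}\label{eq:limit}
(m\theta+j+D)F_Z=\sum\lambda_r(Z',a)\,t^aF_{Z'}+m\kappa\,tF_Z .
\end{equation}
Moreover, $F_Z=e^{-\kappa t}\,\bs_Z$.
\end{prop}

\begin{proof}
\emph{Step 1: the error terms vanish.}
Suppose first that $Z$ is scalar. Let $\eta$ be the limit of the combination $E_k$ with every argument $p+a$ replaced by $\frac12$. Lemmas \ref{lem:harnack} and \ref{lem:tail} bound $\lim E_k(p)$ from below, and \eqref{eq:upper} bounds it from above:
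\[
c\,\eta\,p^{h(Z)+3/2}\,\sM(p)\le\lim E_k(p)\le C\,p^{h(Z)+1}\,\sM(p)\qquad(p\ge1).
\]
So $\eta=0$. Since $E_k$ is bounded at every $p\ge1$, H\"older's inequality gives $\lim E_k=0$. For general $Z$, apply this argument to each scalar part.

Now let $A\to\infty$. We obtain \eqref{eq:limit} with a constant $\kappa(Z)=\lim\kappa_k(Z)$ in place of $\kappa$. Using basic cuts, it continues $\sM_Z$ meromorphically to $\bC$, with poles at the nonpositive integers. We record these poles in the formal series $\sum_a\operatorname{Res}_{p=-a}t^{-p}\sM_Z(p)$, which satisfies the same relations. By \eqref{eq:euler}, its coefficient of $t^0$ is
\[
f_Z=\pr_{V*}\big(\cl(Z)\,t^{-c_1}\hG_X\big)\neq0,
\]
a polynomial in $\log t$. This is also the coefficient of $t^0$ in $\bs_Z$.

\smallskip\noindent\emph{Step 2: $\kappa(Z)$ is constant.}
Let $e_Z$ be the coefficient of $t$ in $\bs_Z$ minus the coefficient of $t$ in the formal series. Comparison with \eqref{eq:exact} gives
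\begin{align*}
(m\theta-m+j+D)e_Z&=\sum\lambda_r(Z',0)e_{Z'}-m\kappa(Z)f_Z,\\
(m\theta+j+D)f_Z&=\sum\lambda_r(Z',0)f_{Z'}.
\end{align*}

For $Z=N_{x,K}$, a basic cut gives $e_Z=\kappa(Z)f_Z$. Any two points of $X$ lie on a rational curve. Take $V=\bP^1$, take the cylinder of constant $K$-jets along this curve, and cut it by sections of $\cO_{\bP^1}(1)$. This shows that $\kappa(N_{x,K})$ is independent of $x$. Call it $\kappa$.

We prove that $d_Z:=e_Z-\kappa f_Z$ vanishes for all $Z\subset J_KX\times V$. Both $e_Z$ and $f_Z$ commute with push-forward in $V$. Replacing $Z$ by a graph, we may assume that $V$ maps to $X$ and that $Z\subset J_KX\times_XV$. We use induction on $\dim Z$, and the case of a point has been done. By the induction hypothesis, every cut of order at most $K$ gives
\[
(m\theta-m+j+D)d_Z=m(\kappa-\kappa(Z))f_Z .
\]
A basic cut gives $(\theta-1)d_Z=(\kappa-\kappa(Z))f_Z$. Any other cut then gives $(j+D)d_Z=0$, and hence $(\kappa-\kappa(Z))(j+D)f_Z=0$.

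If $Z$ contains a nonconstant jet, it has a cut with $j>0$ and $D=0$. Otherwise $Z$ embeds in $V$ with positive dimension, and a cut with $j=0$ and $D=H$ has $Df_Z\ne0$. In both cases $\kappa(Z)=\kappa$. Since $\theta-1$ is injective on polynomials in $\log t$, we get $d_Z=0$.

For an arbitrary cylinder of order at most $K$, a basic cut now gives $\kappa(Z)=\kappa$. In particular $\kappa=\kappa(J)$ is independent of $K$.

\smallskip\noindent\emph{Step 3: identification.}
The relations for basic cuts determine the formal series from the $f_Z$, by induction on the power of $t$ and on the dimension of the image of $Z$ in $X$. So the formal series is the convergent series $e^{-\kappa t}\bs_Z$. It remains to show that $F_Z$ is its sum.

From now on we count the last term of \eqref{eq:limit} as an additional step $Z\to Z$, of level one and weight $\kappa$. Iterate the recursion until the level first reaches at least $2A$:
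\[
\sM_Z(p)=\sum_{\text{chains}}\prod_i\frac{\lambda_i}{p+b_i}\ \sM_{Z'}(p+a).
\]
Here $b_i<2A$ is the level before the $i$th step, and each value occurs at most $n+1$ times. The chain ends at a cylinder $Z'$ of order $O(a)$, with $a\ge2A$.

Compare each term on the line $\operatorname{Re}p=\frac12-A$ with its value at $p=\frac12$. The product grows by a factor of at most $C^A$. By Lemma \ref{lem:tail}, the last factor is multiplied by at most $(C/A)^A$. Hence $\|\sM_Z\|\le(C/A)^A$ on this line. The same formula bounds $\sM_Z$ in vertical strips away from its poles. Apply Mellin inversion against a compactly supported test function, move the contour to this line, and let $A\to\infty$. This gives $F_Z=e^{-\kappa t}\bs_Z$.
\end{proof}

For example, if $X=\bP^1$, then $\hX$ is a quadric cone and $\sM(p)=\Gamma(p)^3/\Gamma(2p)$. In this case $F_J=2e^{-2t}K_0(2t)$ and $\kappa=2$.

\section{Proof of the modified Gamma conjecture I}\label{sec:proof}

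\subsection{Linear cylinders}
The tangent spaces of $J_KX\times V$ are $\bC[\zeta]$-modules, with $\zeta$ acting by zero on $TV$. Call a cylinder \emph{linear} if its tangent space at a general point is a submodule. Both $J$ and $\Delta$ are linear.

\begin{lemma}\label{lem:linear}
Every step from a linear cylinder ends at a linear cylinder. A linear cylinder $Z$ has order at most $h(Z)$, and it has order zero if it dominates $X$.
\end{lemma}

\begin{proof}
Let $r$ be the basic cut, and let $v$ be a prime divisor of the normalization of $Z_k$ with $v(r)>0$. Choose local coordinates $y_i$ of $\bA_k\times V$ whose residues form a transcendence basis of the residue field. Every derivation of that field is induced by a derivation $\partial$ of $\cO_v$ preserving the maximal ideal.

By linearity, $\partial'=\zeta\partial$ is a derivation of $\bC(Z_k)$. It satisfies $\partial'y_i\in\cO_v$, and $\partial'r=0$ because $r$ depends only on $x(0)$. The ring $\cO_v$ is tamely ramified over the localization of $\bC(y)[r]$ at $r=0$. So $\partial'$ also preserves $\cO_v$ and its maximal ideal. Thus the general tangent space of the centre of $v$ is stable under $\zeta$. Shifting and truncating proves the first assertion.

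The normal space of $Z$ has length $h(Z)$, so it is killed by $\zeta^{h(Z)}$. This bounds the order. If $Z$ dominates $X$, then its tangent space surjects onto that of $J_KX$ by Nakayama's lemma. It therefore contains all multiples of $\zeta$, and $Z$ has order zero.
\end{proof}

\subsection{The Laplace representation}
For an integer $l\ge h(Z)$, the recursion gives
\[
-\frac d{dt}\big(t^{-l}F_Z\big)=l\,t^{-l-1}F_Z+\sum_{\text{steps}}\lambda\,t^{-(l+1-a)}F_{Z'},
\]
and $l+1-a\ge h(Z')$. So all these functions are completely monotone. By Bernstein's theorem there are positive $H_*(V)$-valued measures $\nu_{Z,l}$ with
\begin{equation}\label{eq:bernstein}
t^{-l}F_Z=\int e^{-tu}\,d\nu_{Z,l},\qquad \sM_Z(p)=\Gamma(p+l)\int u^{-p-l}\,d\nu_{Z,l}.
\end{equation}
Let $T_0$ be the minimum of the support of $\nu_{J,0}$. By \eqref{eq:return} and \eqref{eq:upper}, $\sM(p+b)\le C(p+1)^b\sM(p)$, so $T_0>0$. By \eqref{eq:upper}, every $\nu_{Z,l}$ is supported in $[T_0,\infty)$.

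\begin{prop}\label{prop:smooth}
The measure $\nu_{\Delta,n}$ has a $C^\infty$ density on $(T_0,\infty)$.
\end{prop}

\begin{proof}
Fix $T_0<u_0<u_1$ and a large integer $R$. Let $Z$ be linear, with $V=X$ and $h(Z)\le l\le R$. Lemmas \ref{lem:linear} and \ref{lem:harnack} give $|\sM_Z(p)|\ge c\,p^{-1/2}\sM(p)|\sM_Z(\frac12)|$ for $p\ge1$, uniformly in $Z$. Also $(\sM(p)/\Gamma(p))^{1/p}\to1/T_0$. Hence there is a $\vartheta<1$, independent of $Z$, such that
\begin{equation}\label{eq:rare}
\int_{u\ge u_0}u^{-i-1}\,d|\nu_{Z,l}|\le C\,u_0^{-i}\,|\sM_Z(\tfrac12)|\le C\vartheta^i\int u^{-i-1}\,d|\nu_{Z,l}|\qquad(i\ge l).
\end{equation}

We expand $\sM_\Delta$ in stages $i=n,n+1,\dots,I-1$. At stage $i$, each term is a multiple of some $\sM_Z(p+a)$, with $Z$ linear and $i-a\ge h(Z)$. Put $b_i=\max\{a,i-R\}$ and substitute
\[
(p+b_i)\,\sM_Z(p+a)=(b_i-a)\,\sM_Z(p+a)+\sum_{\text{steps}}\lambda\,\sM_{Z'}(p+a+a'),
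\]
where $a'$ is the level of the step. By \eqref{eq:bernstein}, the result is a sum over paths $\omega$:
\begin{equation}\label{eq:paths}
\int u^{-p-n}\,d\nu_{\Delta,n}=\sum_\omega B_\omega(p)\int u^{-p-I}\,d\nu_\omega .
\end{equation}
Here the $\nu_\omega$ are positive measures, and
\[
B_\omega(p)=\prod_{i=n}^{I-1}\frac{p+i}{p+b_i}=\prod_{j\ge0}\Big(1+\frac1{p+j}\Big)^{n_j},\qquad0\le n_j\le R .
\]
So $B_\omega$ is the Laplace transform of a positive measure $\beta_\omega$ on $[0,\infty)$, and \eqref{eq:paths} is a sum of convolutions in the variable $\log u$. Split each $\nu_\omega$ at $u_0$. This gives $u^{-n-1}\nu_{\Delta,n}=\nu'+\nu''$, where $\nu'$ comes from the parts with $u<u_0$.

On the two rays $p=1+se^{\pm3\pi\sqrt{-1}/4}$, $s\ge0$, we have $|B_\omega(p)|\le C^RB_\omega(1)$. Indeed, the modulus of $1+1/(p+j)$ divided by its value at $p=1$ is at most $1+C/|p|$ for $j\le2|p|$, and at most $1+C|p|/j^2$ for larger $j$. Inverting along these rays bounds every derivative of $\beta_\omega/B_\omega(1)$ on compact subsets of $(0,\infty)$, uniformly in $\omega$ and $I$. By \eqref{eq:paths} at $p=1$, all derivatives of $\nu'$ are locally bounded on $u>u_1$, uniformly in $I$.

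For $\nu''$, let $i_0\ge n$ be least such that $b_i=i-R$ for all $i_0\le i<I$. Let $\operatorname{Re}p=1$ and $I\ge|p|+R$. Each factor of $B_\omega(p)$ is at most its value at $p=1$ in modulus, and $n_j=R$ for $i_0\le j<I-R$. These factors telescope, so
\[
|B_\omega(p)|\le\big(2(i_0+1)/|p|\big)^RB_\omega(1).
\]

If $b_i>i-R$, then the term at stage $i$ has $l=i-a<R$. Its later expansion convolves with measures on $[0,\infty)$, so whatever it contributes to $\nu''$ comes from the part of $\nu_{Z,l}$ in $u\ge u_0$. By \eqref{eq:rare}, the paths with $b_i>i-R$ contribute a mass of at most $C\vartheta^i$ to $\nu''$. Summing over $i_0$, the Fourier transform of $\nu''$ is $O(|p|^{-R})$ for $|p|\le I-R$, uniformly in $I$.

Both $\nu'$ and $\nu''$ are dominated by a fixed finite measure, so we may take weak limits as $I\to\infty$. It follows that $\nu_{\Delta,n}$ is of class $C^{R-2}$ on $u>u_1$. As $R$ and $u_1>T_0$ were arbitrary, this proves the proposition.
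\end{proof}

\subsection{The wide sector}
Put $T=T_0-\kappa$. By the degree bound in Proposition \ref{prop:quantum}, the correspondence $\alpha_\Delta$ acts on $H^*(X)$ as the identity plus operators that lower the degree. Its inverse is thus polynomial in $t$, and $\bs=\alpha_\Delta^{-1}e^{\kappa t}F_\Delta$.

By Proposition \ref{prop:smooth}, the function $t^{n/2}s_X(1/t)=t^{\mu+n/2}\bs(t)$ is the Laplace transform of a tempered distribution $\psi$ that is supported on $[T,\infty)$ and smooth on $(T,\infty)$. Flatness of $s_X$ becomes
\[
(u-\hat c_1)\,\psi'=-(\mu+n/2+1)\,\psi .
\]
The quantum connection is of exponential type \cite{PoSe,Chen}. Equivalently, this system has regular singularities \cite{Mal}.

On either side of a real singular point $u_*>T$, the function $\psi$ is therefore a finite sum of terms $(u-u_*)^\sigma\log^j(u-u_*)$ times holomorphic functions. Smoothness leaves only nonnegative integral powers, and forces the two Taylor series to agree. So $\psi$ is analytic on $(T,\infty)$.

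Choose $\epsilon>0$ such that the sector $|\arg(u-T)|\le3\epsilon$ contains no non-real eigenvalue of $\hat c_1$. Then $\psi$ extends holomorphically to this sector, with moderate growth at $T$ and at infinity. For large $j$, its $j$-fold primitive $\psi_j$ supported on $[T,\infty)$ is continuous, and its extension is bounded near $T$. In the formula
\[
t^{n/2}s_X(1/t)=t^j\int_T^\infty e^{-tu}\psi_j(u)\,du
\]
we may rotate the ray of integration by $\pm2\epsilon$. Hence $e^{T/z}s_X(z)$ is of moderate growth for $|\arg z|<\pi/2+\epsilon$.

Since $\alpha_J=1$, we also have $F:=\int_X\bs=e^{\kappa t}F_J=\int e^{-tu}d\nu$, where $\nu$ is a positive measure whose support has minimum $T$. It remains to show that $T=\TA$.

\subsection{The conifold value}
In this subsection, chains contain no additional steps. Apply \eqref{eq:exact} to the solution $\bg$, and write $\bg_Z=\sum_dg_{Z,d}t^d$. Iterating gives
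\begin{equation}\label{eq:g}
g_{Z,d}=\sum_{\text{chains}}\prod_i\frac{\lambda_i}{b_i-d}\ g_{Z',0}.
\end{equation}
The sum is over chains from $Z$ to some $Z'$ that have level $d$, and whose level $b_i$ before each step is less than $d$.

The class $g_{Z',0}$ is the restriction of $\cl(Z')$ to a point of $X$, so it vanishes unless $Z'$ dominates $X$. Let $Z$ be linear. By Lemma \ref{lem:linear}, a dominant $Z'$ has order zero, and then $g_{Z',0}$ is the effective class of its general fibre. The length of the chain is determined by the dimension of this class. So all contributions to a given homogeneous part of $g_{Z,d}$ have the same sign.

For $Z=J$, the chains that contribute end at $J$ and have steps $i=0,\dots,d-1$, with $b_i\le i$. As $\bg_J(t)=G_X(-t)$, we get
\[
0\le a_d=d!\sum\prod_i\frac{\lambda_i}{d-b_i}\le\sum\prod_i\lambda_i .
\]
Now apply $t^d(-d/dt)^d=\prod_{i<d}(\theta+i)$ to $F=\bs_J$ and expand by \eqref{eq:exact}. All terms are nonnegative, and the same chains contribute $t^dF\sum\prod\lambda_i$. Hence
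\[
a_d\le\int u^de^{-tu}\,d\nu\Big/\int e^{-tu}\,d\nu\ \longrightarrow\ T^d\qquad(t\to\infty).
\]
The case $d=1$ shows that $T\ge0$, so $\TA\le T$.

Conversely, let $Z_{(i)}$ be the cycle obtained from $J$ by cutting with $i$ general sections of $H=L^m$. Its components are linear. By the agreement of signs, \eqref{eq:exact} gives $|g_{Z_{(i+1)},d}|\le md\,|g_{Z_{(i)},d}|$. Each homogeneous part of $g_{\Delta,d}$ is effective up to sign. Cutting $\Delta$ by general hyperplanes of $V=X$ shows that its degree is the corresponding $g_{Z_{(i)},d}$. Therefore $\|g_{\Delta,d}\|\le C(d+1)^na_d/d!$.

Since $\bg=\alpha_\Delta^{-1}\bg_\Delta$, we have $\|\bg(-t)\|\le e^{(\TA+o(1))t}$ as $t\to+\infty$. On the other hand, $\|\bs(t)\|\le e^{(-T+o(1))t}$. By \eqref{eq:pairing}, $T\le\TA$. This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
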